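\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Controllability of gravity water waves]{The gravity water wave system with a localized surface pressure: Global approximate controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

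\begin{abstract}
We consider periodic gravity water waves over a flat bottom, in any dimension and without surface tension, driven by a pressure on an arbitrarily small open part of the surface. Every initial state of Gevrey class $s<2$, in particular still water, can be steered in any given time arbitrarily close to any smooth state of the same volume. On the way, the surface can be kept close to a prescribed motion. No smallness is assumed. The proof brings a method from fractional inverse problems into control theory: a second-order linearization isolates a quadratic force, and a Runge approximation property of the Dirichlet-to-Neumann map shows that this force is essentially arbitrary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\T^d=(\R/2\pi\mathbb Z)^d$, $d\ge1$, let $\omega\subset\T^d$ be a nonempty open set, and let $g>0$. An ideal fluid in potential motion fills the region $\{0<y<\eta(t,x)\}$, and an external pressure $P(t,x)$ acts on its surface. With $\psi$ the surface value of the velocity potential, the motion obeys the gravity water wave system (see \cite{La13})
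\begin{equation}\label{ww}
\begin{cases}
\p_t\eta=\Lambda_\eta\psi,\\[2pt]
\p_t\psi+g\eta+\dfrac12|\nabla\psi|^2-\dfrac{(\Lambda_\eta\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=-P.
\end{cases}
\end{equation}
Here $\Lambda_\eta$ is the Dirichlet-to-Neumann (DN) map. To define it, reflect the fluid across the bottom and put $\Omega_\eta:=\{(x,y)\in\T^d\times\R:|y|<\eta(x)\}$. The \emph{harmonic extension} of $\psi$ is the harmonic function $\phi$ in $\Omega_\eta$ with $\phi(x,\pm\eta(x))=\psi(x)$. It is even in $y$, and
\[
\Lambda_\eta\psi:=(\p_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}.
\]
Given the first equation of \eqref{ww}, the second is Bernoulli's law $\p_t\phi+\frac12|\nabla\phi|^2+gy+P=0$ on $y=\eta$.

Fix $1<s<2$. A smooth function $u$ belongs to the Gevrey class $G^s$ if, for some $C,R>0$,
\begin{equation}\label{gevrey}
\sup|\p^\gamma u|\le CR^{|\gamma|}\,|\gamma|!^{\,s}\quad\text{for all multi-indices }\gamma.
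\end{equation}
A \emph{$G^s$ solution} of \eqref{ww} is a smooth solution on $[0,T]\times\T^d$, with $\eta>0$, such that $\eta(t)$, $\psi(t)$ and $P(t)$ satisfy \eqref{gevrey} uniformly in $t$. By Theorem~\ref{thm_forward}, it is determined by $P$ and the initial state.

The volume $\int\eta\,dx$ is conserved, and the velocity depends on $\psi$ only through $\nabla\psi$. Which waves can be produced by a pressure supported in $\omega$? Up to an arbitrarily small error, the volume is the only restriction.

\begin{theorem}[Global approximate controllability]\label{thm_main}
Let $T>0$, and let $\eta_0,\psi_0\in G^s(\T^d)$ with $\eta_0>0$. Let $\psi_1\in C^\infty(\T^d)$, and let $\eta^*\in C^\infty([0,T]\times\T^d)$ be a positive function with
\[
\eta^*(0)=\eta_0,\qquad \int_{\T^d}\eta^*(t)\,dx=\int_{\T^d}\eta_0\,dx\quad\text{for all }t.
\]
Then for all $k\in\mathbb N$ and $\delta>0$ there is $P\in C_c^\infty((0,T)\times\omega)$ such that \eqref{ww} has a unique $G^s$ solution on $[0,T]$ starting from $(\eta_0,\psi_0)$, and
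\[
\sup_{0\le t\le T}\|\eta(t)-\eta^*(t)\|_{C^k}+\|\nabla\psi(T)-\nabla\psi_1\|_{C^k}<\delta .
\]
\end{theorem}

Taking $\eta^*$ affine in $t$, we see that the states $(\eta,\nabla\psi)$ reachable from still water in time $T$ are dense, in every Sobolev norm, among the smooth states of the same volume. By time reversal, a dense set of states can be brought exactly to rest.

\subsection{Motivation and relation to earlier work}

The question above is the mathematical form of the pneumatic wave maker problem. The closest earlier result is due to Alazard, Baldi and Han-Kwan \cite{ABH18}. For $d=1$ and \emph{positive surface tension}, they proved exact controllability between \emph{small} states in any time. Zhu \cite{Zh20} extended this to three-dimensional fluids when $\omega$ satisfies the geometric control condition. Both proofs use that short capillary waves travel fast.

Without surface tension the group velocity tends to zero at high frequency. If $\overline\omega\ne\T^d$, the system linearized at rest is therefore not exactly controllable in Sobolev spaces, and the perturbative method has no starting point. Control and stabilization of linear gravity waves are studied in \cite{Mo00,RR85,STW20}. For the nonlinear system, Alazard proved observability and damping estimates for solutions that are assumed to exist \cite{Al18a,Al18b}. We know of no earlier controllability theorem for \eqref{ww} with a localized pressure, even for small waves, and of none for large waves with surface tension.

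Our method comes from inverse problems. Covi, Lai and Yan \cite{CLY25} determine nonlinear terms in a fractional Schr\"odinger equation in two steps. Higher-order linearization, which goes back to \cite{KLU18}, isolates products of solutions of the linear equation. The Runge property of the fractional Laplacian \cite{DSV17,GSU20} then allows these solutions to be replaced by arbitrary functions. They use the products to test unknown coefficients, and we use them to create forces. The link is that $\Lambda_\eta$ is a nonlocal operator of the same kind: for a flat surface and infinite depth it equals $(-\Delta)^{1/2}$. A quick push and pull with profile $f\in C_c^\infty(\omega)$ leaves no trace at first order. At second order it acts, away from $\supp f$, like the pressure impulse
\[
-\frac{(\Lambda_\eta f)^2}{2(1+|\nabla\eta|^2)}.
\]
By the Runge property, $\Lambda_\eta f$ is almost arbitrary there. The sign is no obstacle, because a constant pressure does not move the fluid.

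Several other ingredients have precedents. Second-order terms give new directions of motion in the power series method \cite{Co07}, in the method of Agrachev and Sarychev \cite{AS05}, and in the control of mechanical systems by vibration \cite{BR10}. Large controls of short duration are used systematically in \cite{GHM18}. Glass and Horsin \cite{GH10} used the classical Runge theorem to move fluid particles in a fixed vessel. Our forward theory is a variant of the Cauchy--Kovalevskaya approach to water waves \cite{KN79}. It works in Gevrey classes for the same reason as the theory of weakly hyperbolic equations \cite{LO67}.

We do not obtain exact controllability, and we do not treat initial states of finite smoothness. The Sobolev theory of \eqref{ww} rests on the Taylor sign condition \cite{La13,Wu97}, without which free boundary Euler flows can be ill-posed \cite{Eb87}. Proposition~\ref{prop_taylor} shows that Theorem~\ref{thm_main} is false among solutions obeying that condition. This explains the Gevrey setting: $s<2$ gives well-posedness with no sign condition, and $s>1$ allows compactly supported controls.

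\subsection{Outline of the paper}
Section~\ref{sec:pre} sets up the function spaces and solves the forward problem near an approximate solution. Section~\ref{sec:lin} computes the effect of a short pulse to second order. Section~\ref{sec:proof} contains the Runge property and the proof of Theorem~\ref{thm_main}. The Gevrey estimates are proved in the Appendix.

\section{Preliminaries}\label{sec:pre}

Put $n=d+1$ and $D=\T^d\times(-1,1)$, with points $(\alpha,\beta)$. Functions on $\T^d$ are also viewed as functions on $\overline D$ that do not depend on $\beta$.

\subsection{Function spaces}

A family is \emph{bounded in $G^s$} if \eqref{gevrey} holds with common constants. A sequence \emph{converges in $G^s$} if it is bounded in $G^s$ and converges in $C^\infty$. Boundedness in $G^s$ is preserved by derivatives, products and compositions, by inversion of diffeomorphisms of $\T^d$ with Jacobian bounded below, and by finite-time flows of vector fields tangent to $\p D$; see \cite{Ko79,Ko80} and the Appendix. Since $s>1$, there are cut-off functions in $G^s$. We write $G^s_c(\omega)=G^s\cap C_c^\infty(\omega)$.

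Let $|u|_j=\sum_{|\nu|\le j}\|\p^\nu u\|_{C^{1/2}(\overline D)}$. For $\tau,\sigma\in(0,1]$, define Banach spaces $E^j_\tau$ by the norms
\[
\|u\|_{\tau,j}=\sum_{\gamma\in\mathbb N_0^n}\kappa_\gamma|\p^\gamma u|_j,\qquad
\kappa_\gamma=\frac{\tau^{|\gamma|}\sigma^{\gamma_n}}{|\gamma|!^{\,s}} .
\]
We suppress $\sigma$ from the notation. For any fixed $\sigma$ and $j$, boundedness or convergence in $G^s$ is equivalent to the same property in $E^j_\tau$ for all small $\tau$. From $\binom{\gamma}{\gamma'}\le\binom{|\gamma|}{|\gamma'|}$ we get
\begin{equation}\label{weights}
\binom{\gamma}{\gamma'}\kappa_\gamma\le\kappa_{\gamma'}\kappa_{\gamma-\gamma'}.
\end{equation}
Hence $E^j_\tau$ is an algebra, with a constant independent of $\tau$. From $(m+1)^sa^m\le C(1-a)^{-s}$ for $0<a<1$ we get
\begin{equation}\label{loss}
\|u\|_{\tau',2}\le C_\sigma(\tau-\tau')^{-s}\|u\|_{\tau,1},\qquad 0<\tau'<\tau\le1 .
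\end{equation}

\subsection{The Dirichlet-to-Neumann map}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem_dir}
Let $L=\sum_{1\le|\nu|\le2}A_\nu\p^\nu$ range over a uniformly elliptic family with real coefficients bounded in $G^s(\overline D)$. There are $\sigma,\tau_*,C>0$ such that, for $\tau\le\tau_*$, each map $L:\{q\in E^2_\tau:q|_{\p D}=0\}\to E^0_\tau$ has an inverse of norm at most $C$.
\end{lemma}

\begin{lemma}\label{lem_tan}
Let $\cH$ be $H^1_0(D)$, or the subspace of $H^1(D)$ of functions with mean zero. Let $\cA$ range over a family of uniformly positive definite symmetric matrices bounded in $G^s(\overline D)$. If $w\in\cH$ satisfies $\int_D\cA\nabla w\cdot\nabla\varphi=\ell(\varphi)$ for all $\varphi\in\cH$, then for small $\tau$, uniformly in the family,
\[
\sum_{\gamma_n=0}\kappa_\gamma\|\p^\gamma w\|_{H^1(D)}\le C\sum_{\gamma_n=0}\kappa_\gamma\|\p^\gamma\ell\|_{\cH^*}.
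\]
\end{lemma}

Let $\Theta_\eta(\alpha,\beta)=(\alpha,\beta\eta(\alpha))$, which maps $D$ onto $\Omega_\eta$. Suppose that $\eta$ and $\psi$ are bounded in $G^s$ and that $\eta$ is bounded away from zero. Lemma~\ref{lem_dir}, applied to $\phi\circ\Theta_\eta-\psi$, shows that $\phi\circ\Theta_\eta$ and $\Lambda_\eta\psi$ are bounded in $G^s$. In particular, for fixed $\eta$ the map $\Lambda_\eta$ preserves convergence in $G^s$.

\subsection{The forward problem}

We use Lagrangian variables. Let $S(x,y)=(x,-y)$, and call a map $V$ on $\overline D$ \emph{symmetric} if $V\circ S=S\circ V$. A \emph{configuration} is a symmetric map $X=\mathrm{id}+\xi$, with $\xi\in G^s(\overline D;\R^n)$, which is a diffeomorphism from $\overline D$ onto $\overline{\Omega_\eta}$ for some smooth $\eta=\eta_X>0$ and sends $\{\beta=1\}$ to the upper surface. Thus
\[
X(\alpha,1)=\big(\pi_X(\alpha),\,\eta_X(\pi_X(\alpha))\big),
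\]
where $\pi_X$ is a $G^s$ diffeomorphism of $\T^d$, and $\eta_X\in G^s$. A symmetric $G^s$ map that is $C^1$-close to a configuration is again one, since it is an embedding whose two boundary components are graphs. All Lagrangian maps and velocities below are symmetric.

Write $\nabla_Xq=(DX)^{-T}\nabla q$, $D_XV=DV(DX)^{-1}$ and $\Delta_X=\nabla_X\cdot\nabla_X$. For a function $Q$ on $\T^d$, let $q$ solve
\begin{equation}\label{pressure}
\begin{cases}
\Delta_Xq=-\tr\big((D_XV)^2\big)&\text{in }D,\\
q=g\beta X_n+Q&\text{on }\p D.
\end{cases}
\end{equation}
Then $q$ is even in $\beta$, so $\nabla_Xq$ is symmetric. We split it as
\[
-\nabla_Xq=\cF_g(X,V)+\cB(X)Q,
\]
where $\cF_g(X,V)$ is the value for $Q=0$. The operator $\cB(X)$ is linear and annihilates constants. Moreover, $\cF_g(X,V)=\cF_0(X,V)+g\cF_1(X,0)$, and $\cF_0$ is quadratic in $V$. The equations of motion are
\begin{equation}\label{lag}
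\p_tX=V,\qquad \p_tV=\cF_g(X,V)+\cB(X)Q .
\end{equation}

\begin{lemma}\label{lem_smooth}
Let $\cK$ be a set of configurations that is compact in $C^1$ and bounded in $G^s$. There are $\sigma,\tau_*,\rho>0$ with the following property. For $\tau\le\tau_*$ and $X_*\in\cK$, the ball $\{\|X-X_*\|_{\tau,2}<\rho\}$ consists of configurations. On this ball, $\cF_g(X,V)$ and $\cB(X)Q$ are smooth $E^1_\tau$-valued functions of $X$, $V\in E^1_\tau$, $Q\in E^2_\tau$ and $g\in\R$. Their derivatives of order at most two are bounded on bounded sets, uniformly in $\tau$ and $X_*$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem_dir} to the family $\Delta_{X_*}$, and decrease $\tau_*$ so that $X_*-\mathrm{id}$ and $(DX_*)^{-1}$ are bounded in $E^2_{\tau_*}$. For small $\rho$, a Neumann series in the algebra $E^1_\tau$ shows that $(DX)^{-1}\in E^1_\tau$ is analytic in $X$. So is $\Delta_X$, as an operator from $E^2_\tau$ to $E^0_\tau$. A second Neumann series shows that its Dirichlet inverse is analytic in $X$. The source in \eqref{pressure} lies in $E^0_\tau$, and $g\beta X_n+Q\in E^2_\tau$. Hence $q\in E^2_\tau$ and $\nabla_Xq\in E^1_\tau$ depend analytically on the data. None of the constants depends on $\tau$ or $X_*$.
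\end{proof}

We also need impulsive pressures. A \emph{forcing} on $I=[t_0,t_1]$ is a measure $\bQ=Q(t)\,dt+\sum_iQ_i\delta_{t^i}$ with values in some $E^2_\tau$, where $Q$ is continuous and the sum is finite. Its variation in $E^2_\tau$ is denoted by $|\bQ|$. Given initial data $(X_0,V_0)$ and a path $U=(X,V)$, put
\[
\cT U(t)=\Big(X_0+\int_{t_0}^tV\,dt',\quad V_0+\int_{t_0}^t\cF_g(X,V)\,dt'+\int_{[t_0,t)}\cB(X)\,d\bQ\Big).
\]
Paths are left-continuous, with finitely many jumps, in the norm $\|U\|_\tau=\|X\|_{\tau,2}+\|V\|_{\tau,1}$ for some $\tau$. A \emph{solution of \eqref{lag} with forcing $\bQ$} is a fixed point of $\cT$. At an atom, its velocity jumps by $\cB(X(t^i))Q_i$.

\begin{prop}\label{prop_stab}
In the setting of Lemma~\ref{lem_smooth}, fix $\tau\le\tau_*$ and $M>0$. There are $e_0,C>0$ such that the following holds whenever $|I|+|g|+|\bQ|(I)\le M$. Let $\hat U=(\hat X,\hat V)$ be a path with $\p_t\hat X=\hat V$ and $\|\hat V\|_{\tau,1}\le M$, such that $\hat X$ stays within $\rho/2$ of $\cK$ in $E^2_\tau$. If its defect
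\[
e:=\sup_I\|\cT\hat U-\hat U\|_\tau
\]
is at most $e_0$, then \eqref{lag} has a solution $U$ on $I$ with data $(X_0,V_0)$ and forcing $\bQ$, and
\[
\sup_I\|U-\hat U\|_{\tau/2}\le Ce .
\]
\end{prop}

\begin{proof}
The point is that one derivative is lost for every two integrations in time. Fix $\lambda\in(s/2,1)$. Define $\tau_0=\tau$ and $\tau_{m-1}-\tau_m=c\,m^{-2\lambda/s}$, with $c$ chosen so that $\tau_m\downarrow\tau/2$. Let $U^m=(X^m,V^m)=\cT^m\hat U$ and
\[
x_m=\|X^{m+1}-X^m\|_{\tau_m,2},\qquad v_m=\|V^{m+1}-V^m\|_{\tau_m,1}.
\]
Put $\mu=dt+|\bQ|$. Let $m\ge1$, and suppose that $\sum_{j<m}(x_j+v_j)<\min\{\rho/2,1\}$ on $I$. Then Lemma~\ref{lem_smooth} applies to $U^m$ and $U^{m-1}$ at the radius $\tau_{m-1}$. Together with \eqref{loss}, it gives
\begin{equation}\label{rec}
x_m(t)\le Cm^{2\lambda}\int_{[t_0,t)}v_{m-1}\,d\mu,\qquad
v_m(t)\le C\int_{[t_0,t)}(x_{m-1}+v_{m-1})\,d\mu .
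\end{equation}
Thus $z_m=x_m+(m+1)^\lambda v_m$ satisfies $z_m(t)\le C_1m^\lambda\int_{[t_0,t)}z_{m-1}\,d\mu$. The set of strictly increasing $m$-tuples in $I^m$ has product measure at most $M^m/m!$, also when $\mu$ has atoms. Therefore
\begin{equation}\label{decay}
\sup_Iz_m\le(C_1M)^m\,m!^{\,\lambda-1}\sup_Iz_0,\qquad \sup_Iz_0=e.
\end{equation}
These bounds are summable because $\lambda<1$. For small $e_0$, the assumption made above thus holds for every $m$ by induction. The iterates converge uniformly in $\|\cdot\|_{\tau/2}$ to the required fixed point.
\end{proof}

\begin{theorem}[Equivalence and uniqueness]\label{thm_forward}
Let $\eta_0,\psi_0\in G^s$ with $\eta_0>0$, and let $\phi_0$ be the harmonic extension of $\psi_0$. Put $X_0=\Theta_{\eta_0}$ and $V_0=(\nabla\phi_0)\circ X_0$.
\begin{enumerate}
\item[(a)] A $G^s$ solution of \eqref{ww} starting from $(\eta_0,\psi_0)$ gives a solution of \eqref{lag} starting from $(X_0,V_0)$, with $\eta_X=\eta$, $V=(\nabla\phi)\circ X$ and $Q=P\circ\pi_X$.
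\item[(b)] Every solution of \eqref{lag} starting from $(X_0,V_0)$, with forcing $Q\,dt$ and $Q\in C^\infty([0,T];E^2_\tau)$, arises in this way.
\item[(c)] For given $P$, at most one $G^s$ solution starts from $(\eta_0,\psi_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The vector field $(D\Theta_\eta)^{-1}\big((\nabla\phi)\circ\Theta_\eta-\p_t\Theta_\eta\big)$ is smooth, symmetric and bounded in $G^s$. By the first equation of \eqref{ww}, it is tangent to $\p D$. Let $\Xi$ be its flow and $X=\Theta_\eta\circ\Xi$. The $X(t)$ are configurations bounded in $G^s$, and $\p_tX=(\nabla\phi)\circ X$. The function $q=-(\p_t\phi+\frac12|\nabla\phi|^2)\circ X$ satisfies $\p_t^2X=-\nabla_Xq$. It solves \eqref{pressure} by Bernoulli's law and the harmonicity of $\phi$.

(b) Using Lemma~\ref{lem_smooth} and \eqref{loss} repeatedly, we see that $(X,V)$ is smooth in time. By \eqref{pressure} and \eqref{lag},
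\[
\p_t\tr(D_XV)=-\Delta_Xq-\tr\big((D_XV)^2\big)=0,\qquad
\p_t\big((DX)^TV\big)=\nabla\big(\tfrac12|V|^2-q\big).
\]
Define $\phi$ by $\phi\circ X=\phi_0\circ X_0+\int_0^t(\frac12|V|^2-q)\,dt'$. The second identity gives $V=(\nabla\phi)\circ X$, and the first gives $\Delta\phi=0$. Also, $\phi$ is even in $y$, and $(\p_t\phi+\frac12|\nabla\phi|^2)\circ X=-q$. On the surface this is Bernoulli's law with $P=Q\circ\pi_X^{-1}$. Differentiating $X_n(t,\alpha,1)=\eta(t,\pi_X(\alpha))$ in time gives the first equation of \eqref{ww}. The Gevrey bounds follow by composition with $\pi_X^{-1}$.

(c) Two such solutions give, by (a), solutions $U$ and $\tilde U$ of \eqref{lag} with the same data. By the mean value formula, $Q-\tilde Q$ is the scalar product of $(X-\tilde X)|_{\beta=1}$ with a vector bounded in $G^s$. Hence $\|Q-\tilde Q\|_{\tau,2}\le C\|X-\tilde X\|_{\tau,2}$, uniformly for small $\tau$. If $U$ and $\tilde U$ agree at some time, they lie in a common ball of Lemma~\ref{lem_smooth} for a short time afterwards. There, $x_m=\|X-\tilde X\|_{\tau_m,2}$ and $v_m=\|V-\tilde V\|_{\tau_m,1}$ satisfy \eqref{rec}. They tend to zero by the inequality in \eqref{decay}, so $U=\tilde U$ on this short interval. By continuity, $U=\tilde U$ on $[0,T]$. The formula for $\phi$ in (b) completes the proof.
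\end{proof}

\section{Linearization}\label{sec:lin}

Let $\eta,f\in G^s(\T^d)$ with $\eta>0$, and let $h$ be the harmonic extension of $f$ to $\Omega_\eta$. We put
\[
\se_\eta(f)(x):=\tfrac12|\nabla h|^2(x,\eta(x))\in G^s(\T^d).
\]
Where $f$ vanishes on an open set, $\nabla h$ is normal to the surface. Hence
\begin{equation}\label{eoff}
\se_\eta(f)=\frac{(\Lambda_\eta f)^2}{2(1+|\nabla\eta|^2)}\quad\text{outside }\supp f.
\end{equation}
Fix $\vartheta\in C_c^\infty((0,1))$ with $\int_0^1(\vartheta')^2=1$.

\begin{prop}\label{prop_pulse}
Let $X_0$ be a configuration, $\eta=\eta_{X_0}$, and $V_0\in G^s(\overline D;\R^n)$. For a function $u$ on $\T^d$ write $u^\flat=u\circ\pi_{X_0}$. Given $f,r\in G^s(\T^d)$, define the pulse
\begin{equation}\label{pulse}
Q_\eps(t)=\eps^{-3}\vartheta''(t/\eps^2)f^\flat+\eps^{-2}\vartheta'(t/\eps^2)^2r^\flat .
\end{equation}
There is $\tau>0$ such that, for all small $\eps>0$, system \eqref{lag} has a solution on $[0,\eps^2]$ with data $(X_0,V_0)$ and forcing $Q_\eps\,dt$, and
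\[
\sup_t\|X(t)-X_0\|_{\tau,2}+\big\|V(\eps^2)-V_0-\cB(X_0)\big(r-\se_\eta(f)\big)^\flat\big\|_{\tau,1}=O(\eps).
\]
\end{prop}

\begin{proof}
Set $\tilde X(\theta)=X(\eps^2\theta)$ for $0\le\theta\le1$. The problem becomes
\begin{equation}\label{scaled}
\tilde X''=\cF_{\eps^4g}(\tilde X,\tilde X')+\cB(\tilde X)\big(\eps\vartheta''f^\flat+\eps^2(\vartheta')^2r^\flat\big),\qquad
\tilde X(0)=X_0,\quad\tilde X'(0)=\eps^2V_0 .
\end{equation}
The first-order linearization at $\eps=0$ is solved by $\vartheta Y$, where $Y=\cB(X_0)f^\flat$. Put
\[
Y_1=\p_\lambda\big|_{\lambda=0}\,\cB(X_0+\lambda Y)f^\flat .
\]
The second-order term $Z$ is then defined by
\[
Z''=(\vartheta')^2\big(\cF_0(X_0,Y)+\cB(X_0)r^\flat\big)+\vartheta\vartheta''Y_1,\qquad Z(0)=0,\quad Z'(0)=V_0 .
\]
By Lemma~\ref{lem_smooth} with $\cK=\{X_0\}$, all these fields are in $G^s$, hence in $E^2_\tau$ for small $\tau$. By Taylor's formula, $X_0+\eps\vartheta Y+\eps^2Z$ solves \eqref{scaled} up to $O(\eps^3)$ in $E^1_\tau$, with the exact initial data. Proposition~\ref{prop_stab} gives a solution of \eqref{scaled} at distance $O(\eps^3)$, after halving $\tau$. Thus $X-X_0=O(\eps)$. Since $\vartheta'(1)=0$ and $\int_0^1\vartheta\vartheta''=-1$,
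\begin{equation}\label{vend}
V(\eps^2)=Z'(1)+O(\eps)=V_0+\cB(X_0)r^\flat+\cF_0(X_0,Y)-Y_1+O(\eps).
\end{equation}

It remains to compute the last two fields. Let $h$ be the harmonic extension of $f$, so that $Y=-(\nabla h)\circ X_0$. Put $K=\frac12|\nabla h|^2$, and let $H$ be the harmonic extension of $\se_\eta(f)$. Then $\Delta(H-K)=-\tr((D^2h)^2)$ in $\Omega_\eta$, and $H-K=0$ on $\p\Omega_\eta$. Comparison with \eqref{pressure} gives
\[
\cF_0(X_0,Y)=(\nabla K-\nabla H)\circ X_0 .
\]
Next, let $X_\lambda=X_0+\lambda Y$. Let $q_\lambda$ solve $\Delta_{X_\lambda}q_\lambda=0$ with boundary value $f^\flat$, and put $h_\lambda=q_\lambda\circ X_\lambda^{-1}$. A dot will denote the derivative at $\lambda=0$. The function $\dot h$ is harmonic, and $\dot q=(\dot h-|\nabla h|^2)\circ X_0$ vanishes on $\p D$. Hence $\dot h=2H$. Differentiating $\cB(X_\lambda)f^\flat=-(\nabla h_\lambda)\circ X_\lambda$, we find
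\[
Y_1=(-\nabla\dot h+D^2h\,\nabla h)\circ X_0=(\nabla K-2\nabla H)\circ X_0 .
\]
Therefore $\cF_0(X_0,Y)-Y_1=(\nabla H)\circ X_0=-\cB(X_0)\se_\eta(f)^\flat$. Inserting this in \eqref{vend} proves the claim.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first show that the impulses $r-\se_\eta(f)$, with $f$ and $r$ supported in $\omega$, approximate every impulse up to a constant. We then produce the desired motion by finitely many impulses on the whole surface, and replace them one at a time by pulses in $\omega$.

\subsection{Runge approximation}

Proposition~\ref{prop_stab} tolerates only errors that are small in a Gevrey norm, so density in a Sobolev space would not suffice. We use the Lax--Malgrange theorem \cite{Ma56} in the following form. If $\mathcal O\subset\T^d\times\R$ is open and its complement has no compact component, then every harmonic function on $\mathcal O$ is a locally uniform limit of functions harmonic on all of $\T^d\times\R$.

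Fix open balls $B_0\Subset B_1\Subset B_2\Subset\omega$. Choose $\zeta\in G^s_c(B_2)$ with $\zeta=1$ on $B_1$. Choose $\chi\in G^s(\T^d)$ with $\chi=0$ on $B_2$ and $1-\chi\in G^s_c(\omega)$.

\begin{prop}\label{prop_runge}
Let $\eta,b\in G^s(\T^d)$ with $\eta>0$. There are $f_j\in G^s_c(B_2)$ such that $\chi\Lambda_\eta f_j\to\chi b$ in $G^s$.
\end{prop}

\begin{proof}
By the Cauchy data of a function $u$ we mean the values of $u$ and $\p_yu-\nabla\eta\cdot\nabla_xu$ on $y=\eta$, as functions of $x$.

\textbf{Step 1 (Harmonic functions near the surface):}
In the coordinates $(x,\beta)$ with $\beta=y-\eta(x)$, the Laplacian is $\operatorname{div}(\cA\nabla\,\cdot\,)$, where
\[
\cA=\begin{pmatrix}I&-\nabla\eta\\-\nabla\eta^T&1+|\nabla\eta|^2\end{pmatrix}.
\]
The Cauchy data of $w$ are the values of $w$ and $Jw:=(\cA\nabla w)_n$ at $\beta=0$. Let $w\in H^1_0(D)$ solve
\[
\int_D\cA\nabla w\cdot\nabla\varphi=\int_{\T^d}b\,\varphi(\cdot,0)\quad\text{for all }\varphi\in H^1_0(D).
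\]
By Lemma~\ref{lem_tan}, the $x$-derivatives of $w$ and $\nabla w$ obey bounds of the form \eqref{gevrey} in $L^2(D)$. On each half of $D$ the same holds for $\p_\beta Jw=-\sum_{i\le d}\p_i(\cA\nabla w)_i$. By the Sobolev embeddings in $\beta$ and in $x$, the functions $w(\cdot,\beta)$ and $Jw(\cdot,\beta)$ are bounded in $G^s(\T^d)$ and converge in $G^s$ as $\beta\to0\pm$. The two limits of $w$ agree, and $Jw(\cdot,0-)-Jw(\cdot,0+)=b$.

Since $\cA$ does not depend on $\beta$, for $j\ge2$ the function
\[
u_j(x,y)=w\big(x,y-\eta(x)-\tfrac1j\big)-w\big(x,y-\eta(x)+\tfrac1j\big)
\]
is harmonic where $|y-\eta(x)|<1/j$. Its Cauchy data tend to $(0,b)$ in $G^s$.

\textbf{Step 2 (Entire harmonic functions):}
For $1/j<\min\eta$, extend $u_j$ evenly in $y$ and consider it on
\[
\mathcal O_j=\big\{(x,y):x\notin\overline{B_0},\ \big||y|-\eta(x)\big|<1/j\big\}.
\]
The complement of $\mathcal O_j$ consists of three layers joined by the tube $\overline{B_0}\times\R$, so it is connected and unbounded. Hence $u_j$ is a locally uniform limit on $\mathcal O_j$ of functions harmonic on $\T^d\times\R$. Passing to even parts, we may take these even in $y$.

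For a harmonic function $v$, the interior estimates bound $|\p^\gamma v|$ on the compact set $\Gamma=\{(x,\eta(x)):x\notin B_1\}$ by $C_j^{|\gamma|}|\gamma|!$ times the supremum of $|v|$ on a compact neighborhood of $\Gamma$ in $\mathcal O_j$. As $s>1$, we have $\sup_mC_j^m\,m!^{\,1-s}<\infty$. So there is an even harmonic function $H_j$ on $\T^d\times\R$ with
\[
|\p^\gamma(H_j-u_j)|\le j^{-1}|\gamma|!^{\,s}\quad\text{on }\Gamma,\text{ for all }\gamma.
\]
It follows that the Cauchy data of $H_j$ tend to $(0,b)$ in $G^s(\T^d\setminus B_1)$.

\textbf{Step 3 (Cutting off):}
The Cauchy data of $H_j$ are $(\psi_j,\Lambda_\eta\psi_j)$, where $\psi_j=H_j|_{y=\eta}\in G^s(\T^d)$. By Step 2, $(1-\zeta)\psi_j\to0$ and $\chi\Lambda_\eta\psi_j\to\chi b$ in $G^s(\T^d)$. With $f_j=\zeta\psi_j$ we obtain
\[
\chi\Lambda_\eta f_j=\chi\Lambda_\eta\psi_j-\chi\Lambda_\eta\big((1-\zeta)\psi_j\big)\to\chi b\quad\text{in }G^s.\qedhere
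\]
\end{proof}

\begin{lemma}\label{lem_dense}
Let $\eta,\Pi\in G^s(\T^d)$ with $\eta>0$. There are $c\in\R$ and $f_j,r_j\in G^s_c(\omega)$ such that $r_j-\se_\eta(f_j)+c\to\Pi$ in $G^s$.
\end{lemma}

\begin{proof}
Take $c>\max\Pi$, and apply Proposition~\ref{prop_runge} to $b=\big(2(c-\Pi)(1+|\nabla\eta|^2)\big)^{1/2}$. By \eqref{eoff}, $\chi^2\se_\eta(f_j)\to\chi^2(c-\Pi)$ in $G^s$. Put $r_j=(1-\chi^2)(\Pi-c+\se_\eta(f_j))$. Then
\[
r_j-\se_\eta(f_j)=(1-\chi^2)(\Pi-c)-\chi^2\se_\eta(f_j)\to\Pi-c.\qedhere
\]
\end{proof}

\subsection{Localizing the pressure}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
All solutions of \eqref{lag} on $[0,T]$ will start from the data $(X_0,V_0)$ of Theorem~\ref{thm_forward}. For such a solution $U=(X,V)$, let $(v',v_n)(x)=V(T,\pi_{X(T)}^{-1}(x),1)$ be the final surface velocity, and put
\[
\cE(U)=\sup_t\|\eta_{X(t)}-\eta^*(t)\|_{C^k}+\|v'+v_n\nabla\eta_{X(T)}-\nabla\psi_1\|_{C^k}.
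\]
If $U$ comes from a solution of \eqref{ww}, this is the error in Theorem~\ref{thm_main}. The inequality $\cE(U)<\delta$ survives perturbations that are small in $C^\infty$ for $V(T)$ and, uniformly in $t$, for $X(t)$.

\textbf{Step 1 (A pressure on the whole surface):}
Let $\bar\psi_1$ be a trigonometric polynomial close to $\psi_1$ in $C^{k+1}$. Let $\tilde\eta$ be $\eta_0$ plus a high Fourier truncation in $x$ of $\eta^*-\eta_0$. Put
\[
\bar\eta(t)=\tilde\eta(t)+a_0(t)\big(\Lambda_{\eta_0}\psi_0-\p_t\tilde\eta(0)\big)+a_1(t)\big(\Lambda_{\tilde\eta(T)}\bar\psi_1-\p_t\tilde\eta(T)\big).
\]
Here $a_0,a_1$ are smooth, uniformly small and zero at both endpoints, with $a_0'(0)=a_1'(T)=1$ and $a_0'(T)=a_1'(0)=0$. Then $\bar\eta$ is a smooth path in a finite-dimensional subspace of $G^s$. It is positive, has constant volume, and is as close to $\eta^*$ in $C([0,T];C^k)$ as we wish.

Since $\p_t\bar\eta$ has mean zero, we can solve the Neumann problem
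\[
\int_{\Omega_{\bar\eta}}\nabla\bar\phi\cdot\nabla\varphi=\int_{\T^d}\p_t\bar\eta\,\big(\varphi(x,\bar\eta)+\varphi(x,-\bar\eta)\big)\,dx\quad\text{for all }\varphi\in H^1(\Omega_{\bar\eta}),
\]
with $\bar\phi\circ\Theta_{\bar\eta}$ of mean zero. The surface value $\bar\psi$ is smooth in $(t,x)$, and $\Lambda_{\bar\eta}\bar\psi=\p_t\bar\eta$. Pull the problem back to $D$, and apply Lemma~\ref{lem_tan} to it and to its time derivative. This shows that $\bar\psi$ and $\p_t\bar\psi$ are bounded in $G^s$. After adding a constant, we have $\bar\psi(0)=\psi_0$ and $\nabla\bar\psi(T)=\nabla\bar\psi_1$.

Define $\bar P$ by the second equation of \eqref{ww}. Theorem~\ref{thm_forward}(a) gives a solution $\bar U=(\bar X,\bar V)$ of \eqref{lag} with forcing $\bar Q\,dt$. We choose the approximations above so that $\cE(\bar U)<\delta$.

\textbf{Step 2 (Finitely many impulses):}
Let $t_l=lT/N$ and $Q_l=(T/N)\bar Q(t_l)$, and consider the forcing $\sum_{l=1}^{N-1}Q_l\delta_{t_l}$. Take $\cK=\bar X([0,T])$ and a small $\tau$. The variation of this forcing is bounded independently of $N$. The defect of $\bar U$ is the error of the Riemann sums of the continuous $E^1_\tau$-valued function $\cB(\bar X)\bar Q$, so it tends to zero as $N\to\infty$. By Proposition~\ref{prop_stab}, for some large $N$ there is a solution with this forcing and with $\cE<\delta$. We fix $N$.

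\textbf{Step 3 (Removing the impulses):}
We prove by induction on $l=1,\dots,N$ that there is a solution $U$ on $[0,T]$ with $\cE(U)<\delta$ and forcing
\[
Q\,dt+\sum_{i=l}^{N-1}Q_i\delta_{t_i},
\]
where $Q\in C_c^\infty((0,t_l);E^2_\tau)$ for some $\tau$, and
\begin{equation}\label{support}
\pi_{X(t)}(\alpha)\in\omega\quad\text{for all }(t,\alpha)\in\supp Q.
\end{equation}
Step 2 is the case $l=1$, with $Q=0$. Suppose that the claim holds for some $l<N$. We leave $U$ unchanged on $[0,t_l]$, and write $\eta=\eta_{X(t_l)}$ and $\pi=\pi_{X(t_l)}$.

Apply Lemma~\ref{lem_dense} to $\Pi=Q_l\circ\pi^{-1}$. It gives
\[
Q_l^j:=\big(r_j-\se_\eta(f_j)+c\big)\circ\pi\to Q_l\quad\text{in }G^s.
\]
If $Q_l$ is replaced by $Q_l^j$, the defect of $U$ on $[t_l,T]$ is $\|\cB(X(t_l))(Q_l^j-Q_l)\|_{\tau,1}$. For a fixed small $\tau$, this tends to zero. By Proposition~\ref{prop_stab} with $\cK=X([0,T])$, for some large $j$ there is a solution with the modified impulse and with $\cE<\delta$. We fix $j$ and call this solution $U$ again.

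Now replace the impulse $Q_l^j$ by the pulse \eqref{pulse} with profiles $f_j$ and $r_j$, acting on $[t_l,t_l+\eps^2]$. By Proposition~\ref{prop_pulse}, the configuration stays within $O(\eps)$ of $X(t_l)$ during the pulse. In particular, \eqref{support} holds for small $\eps$. Since $\cB$ annihilates constants, the state at the end of the pulse converges in $G^s$, as $\eps\to0$, to
\[
\big(X(t_l),\,V(t_l)+\cB(X(t_l))Q_l^j\big).
\]
This is also the limit of $U(t_l+\eps^2)$. So, with the new state as initial value, the defect of $U$ on $[t_l+\eps^2,T]$ tends to zero for a fixed small $\tau$. Proposition~\ref{prop_stab} applies with constants independent of $\eps$. It continues the new solution up to time $T$, arbitrarily close to $U$. For small $\eps$, with $\eps^2<T/N$, we obtain the claim for $l+1$.

When $l=N$, no impulse is left. Theorem~\ref{thm_forward}(b) gives a $G^s$ solution of \eqref{ww} with $P=Q\circ\pi_X^{-1}$, and $P\in C_c^\infty((0,T)\times\omega)$ by \eqref{support}. Its error is $\cE(U)<\delta$, and it is unique by Theorem~\ref{thm_forward}(c).
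\end{proof}

\subsection{The Taylor sign condition}

Let $p=-\p_t\phi-\frac12|\nabla\phi|^2-gy$ be the pressure in the fluid, and let $\mathfrak a=-\p_yp|_{y=\eta}$. The Taylor sign condition requires $\mathfrak a$ to be positive. Even small motions may force it to fail.

\begin{prop}\label{prop_taylor}
Suppose that $\overline\omega\ne\T^d$. Let $u\in C^\infty(\T^d)$ have mean zero and equal $-1$ outside $\omega$. Let $\lambda>0$ be small and $gT^2\le\lambda$. Then no smooth solution of \eqref{ww} starting from $(1,0)$, with $P$ supported in $\omega$ and $\mathfrak a\ge0$, satisfies
\[
\sup_{0\le t\le T}\|\eta(t)-1-\lambda tu/T\|_{C^1}<\lambda/2 .
\]
\end{prop}

\begin{proof}
For such a solution, $|\eta-1|+|\nabla\eta|=O(\lambda)$. Follow a surface particle $(x(t),y(t))$ that starts at a fixed point outside $\overline\omega$. While it stays outside, $p$ vanishes on the surface near it. Hence $\ddot x=-\mathfrak a\nabla\eta$ and $\ddot y=\mathfrak a-g$. It follows that
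\[
0\le\int_0^t(t-t')\,\mathfrak a\,dt'=y(t)-1+\tfrac12gt^2=O(\lambda),\qquad |x(t)-x(0)|=O(\lambda^2).
\]
For small $\lambda$ the particle therefore never reaches $\overline\omega$, and $y(T)\ge1-\lambda/2$. This contradicts $y(T)=\eta(T,x(T))<1-\lambda/2$.
\end{proof}

\appendix
\section{Proofs of the Gevrey estimates}

We first recall why compositions and flows preserve Gevrey bounds up to the boundary. Put $[\Xi]_\tau=\sum_{m\ge1}\tau^m m!^{-s}\sup\|D^m\Xi\|$, and suppose that $\|D^ju\|\le CR^jj!^{\,s}$ for all $j$. Fa\`a di Bruno's formula and the inequality $j!\,m_1!\cdots m_j!\le(m_1+\dots+m_j)!$, valid for $m_i\ge1$, give
\[
[u\circ\Xi]_\tau\le C\sum_{j\ge1}\big(R[\Xi]_\tau\big)^j.
\]
The same holds when the sums defining $[\,\cdot\,]_\tau$ are truncated. If $\Xi_t$ is the flow of a time-dependent field with these bounds, Gronwall's lemma gives $[\Xi_t]_\tau\le\tau e^{2CRt}$ as long as the right side is below $1/(2R)$. For small $\tau$ this covers $[0,T]$.

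\begin{proof}[Proof of Lemma~\ref{lem_dir}]
We follow the classical scheme of \cite{MN57}. For $F\in E^0_\tau$, the Dirichlet problem $Lq=F$ has a unique solution $q\in C^\infty(\overline D)$. If $\gamma_n=0$, then $\p^\gamma q$ vanishes on $\p D$. The maximum principle and the Schauder estimate give
\[
|\p^\gamma q|_2\le C|L\p^\gamma q|_0.
\]
If $\gamma_n\ge1$, we express $\p_n^2\p^\gamma q$ through $L\p^\gamma q$ and the other derivatives, and get
\[
|\p^\gamma q|_2\le C\Big(|L\p^\gamma q|_0+|\p^{\gamma-e_n}q|_2+\sum_{i\le d}|\p^{\gamma-e_n+e_i}q|_2\Big).
\]
In this case $\kappa_\gamma\le\sigma\kappa_{\gamma-e_n}$ and $\kappa_\gamma=\sigma\kappa_{\gamma-e_n+e_i}$. Let $\Sigma_m=\sum_{|\gamma|\le m}\kappa_\gamma|\p^\gamma q|_2$. By the Leibniz rule and \eqref{weights},
\[
\sum_{|\gamma|\le m}\kappa_\gamma|L\p^\gamma q|_0\le\|F\|_{\tau,0}+\Sigma_m\sum_\nu\sum_{\gamma\ne0}\kappa_\gamma|\p^\gamma A_\nu|_0\le\|F\|_{\tau,0}+C\tau\Sigma_m
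\]
for small $\tau$. Altogether $\Sigma_m\le C\|F\|_{\tau,0}+C(\tau+\sigma)\Sigma_m$, with $C$ independent of $m$, $\tau$, $\sigma$ and $L$. Choose $\sigma$ and $\tau_*$ with $C(\tau_*+\sigma)\le1/2$, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_tan}]
We may assume that the right side is finite. The space $\cH$ is invariant under translations in $\alpha$, and the form is coercive on it. By difference quotients, $\p^\gamma w\in\cH$ whenever $\gamma_n=0$, and
\[
\|\p^\gamma w\|_{H^1}\le C\|\p^\gamma\ell\|_{\cH^*}+C\sum_{0\ne\gamma'\le\gamma}\binom{\gamma}{\gamma'}\|\p^{\gamma'}\cA\|_{L^\infty}\|\p^{\gamma-\gamma'}w\|_{H^1}.
\]
Multiply by $\kappa_\gamma$ and sum over $|\gamma|\le m$. By \eqref{weights}, the last term contributes at most $C\tau$ times the left side. For small $\tau$ it can be absorbed, and we let $m\to\infty$.
\end{proof}

\begin{thebibliography}{99}

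\bibitem{AS05} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.}, 7, 2005.

\bibitem{Al18a} T.~Alazard. Boundary observability of gravity water waves. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35, 2018.

\bibitem{Al18b} T.~Alazard. Stabilization of gravity water waves. \emph{J. Math. Pures Appl.}, 114, 2018.

\bibitem{ABH18} T.~Alazard, P.~Baldi, and D.~Han-Kwan. Control of water waves. \emph{J. Eur. Math. Soc.}, 20, 2018.

\bibitem{BR10} A.~Bressan and F.~Rampazzo. Moving constraints as stabilizing controls in classical mechanics. \emph{Arch. Ration. Mech. Anal.}, 196, 2010.

\bibitem{Co07} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.

\bibitem{CLY25} G.~Covi, R.-Y. Lai, and L.~Yan. The higher-order fractional Schr\"odinger equation with nonlinear local perturbations: Uniqueness. arXiv preprint, November 2025.

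\bibitem{DSV17} S.~Dipierro, O.~Savin, and E.~Valdinoci. All functions are locally $s$-harmonic up to a small error. \emph{J. Eur. Math. Soc.}, 19, 2017.

\bibitem{Eb87} D.~G. Ebin. The equations of motion of a perfect fluid with free boundary are not well posed. \emph{Comm. Partial Differential Equations}, 12, 1987.

\bibitem{GSU20} T.~Ghosh, M.~Salo, and G.~Uhlmann. The Calder\'on problem for the fractional Schr\"odinger equation. \emph{Anal. PDE}, 13, 2020.

\bibitem{GH10} O.~Glass and T.~Horsin. Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches. \emph{J. Math. Pures Appl.}, 93, 2010.

\bibitem{GHM18} N.~Glatt-Holtz, D.~Herzog, and J.~Mattingly. Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. \emph{Ann. PDE}, 4, 2018.

\bibitem{KN79} T.~Kano and T.~Nishida. Sur les ondes de surface de l'eau avec une justification math\'ematique des \'equations des ondes en eau peu profonde. \emph{J. Math. Kyoto Univ.}, 19, 1979.

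\bibitem{Ko79} H.~Komatsu. The implicit function theorem for ultradifferentiable mappings. \emph{Proc. Japan Acad. Ser. A}, 55, 1979.

\bibitem{Ko80} H.~Komatsu. Ultradifferentiability of solutions of ordinary differential equations. \emph{Proc. Japan Acad. Ser. A}, 56, 1980.

\bibitem{KLU18} Y.~Kurylev, M.~Lassas, and G.~Uhlmann. Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations. \emph{Invent. Math.}, 212, 2018.

\bibitem{La13} D.~Lannes. \emph{The Water Waves Problem}. American Mathematical Society, 2013.

\bibitem{LO67} J.~Leray and Y.~Ohya. \'Equations et syst\`emes non-lin\'eaires, hyperboliques non-stricts. \emph{Math. Ann.}, 170, 1967.

\bibitem{Ma56} B.~Malgrange. Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution. \emph{Ann. Inst. Fourier}, 6, 1956.

\bibitem{MN57} C.~B. Morrey and L.~Nirenberg. On the analyticity of the solutions of linear elliptic systems of partial differential equations. \emph{Comm. Pure Appl. Math.}, 10, 1957.

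\bibitem{Mo00} S.~Mottelet. Controllability and stabilization of a canal with wave generators. \emph{SIAM J. Control Optim.}, 38, 2000.

\bibitem{RR85} R.~M. Reid and D.~L. Russell. Boundary control and stability of linear water waves. \emph{SIAM J. Control Optim.}, 23, 1985.

\bibitem{STW20} P.~Su, M.~Tucsnak, and G.~Weiss. Stabilizability properties of a linearized water waves system. \emph{Systems Control Lett.}, 139, 2020.

\bibitem{Wu97} S.~Wu. Well-posedness in Sobolev spaces of the full water wave problem in 2-D. \emph{Invent. Math.}, 130, 1997.

\bibitem{Zh20} H.~Zhu. Control of three dimensional water waves. \emph{Arch. Ration. Mech. Anal.}, 236, 2020.

\end{thebibliography}

\end{document}
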